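\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\A{{\mathbb A}}
\newcommand\E{{\mathbf E}}
\newcommand\Prob{{\mathbf P}}
\newcommand\ind{{\mathbf 1}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\begin{document}

\title[Planar Brownian motion on smooth curves]{Planar Brownian motion on smooth curves: rectifiability and X-ray images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Planar Brownian motion, Lipschitz graph, rectifiability, X-ray transform, microballs, Gaussian free field.}
\subjclass[2020]{60J65, 28A75, 60G17, 44A12, 60G60}

\begin{abstract}
We study the intersection of a planar Brownian path with curves that may be chosen after the path has been drawn. We prove that almost surely some $C^1$ curve, hence some Lipschitz graph, meets the path in a set of positive length. This answers a question recorded by M\"orters and Peres. We also determine how smooth such a curve can be: the critical modulus of continuity of its tangent is $(\log 1/r)^{-1/2}$, up to a power of $\log\log 1/r$. Both results rest on the square root irregularity of the X-ray transforms of fields built from balls of all sizes.
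\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the sets that a planar Brownian path has in common with smooth curves. Let $B$ be a Brownian motion in $\C$ started at $0$. We call $B[0,1]$ its \emph{trace}, and \emph{length} means one-dimensional Hausdorff measure. Points are polar, so by Fubini's theorem a rectifiable curve fixed in advance almost surely meets the trace in a set of zero length. The matter is less clear when the curve is allowed to depend on the path.

Burdzy \cite{Bu} asked for the least dimension of an arc contained in the trace. The loop erasure constructed by Zhan \cite{Zh} shows that it is at most $5/4$. In the other direction, Pemantle \cite{Pe} proved that the trace contains no line segment, by estimating the probability that a Wiener sausage nearly covers a given segment. Whether some Lipschitz curve meets the trace in a set of positive length is asked, next to Burdzy's question, in the list of open problems that closes the book of M\"orters and Peres \cite{MP}. To our knowledge this has not been answered. We show that the answer is yes.

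Our starting point is the work of Bierm\'e and Estrade \cite{BE} on microballs. They count the balls of a Poisson family with power law radii that contain a given point. They find that integration along lines, that is, the X-ray transform, raises the local self-similarity index of this field from $m$ to $m+1/2$. The reason is that, when a unit segment is displaced by $\theta$, the change in the integral comes from about $1/\theta$ independent groups of balls of radius $\theta$. We use this mechanism in the limiting case $m=0$, with small pieces of the Brownian path in the role of the balls. Bending a segment by an angle $\theta$ changes the X-ray image of the path by about $\sqrt\theta$, and changes the length by only $\theta^2$. By bending to the better side at every scale, a curve of finite length can be steered into the trace. The same square root limits what a smoother curve can achieve.

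Smoothness will be measured on the following scale.

\begin{defn}
For $\kappa\in\R$ and small $r>0$, put
$$\omega_\kappa(r)=\Big(\log\frac1r\Big)^{-1/2}\Big(\log\log\frac1r\Big)^{\kappa}.$$
A \emph{curve of class $\mathcal C_\kappa$} is the image of a $C^1$ map $\gamma$ from a compact interval to $\C$ such that $\gamma'$ does not vanish and
$$\sup_{|s-t|\le r}|\gamma'(s)-\gamma'(t)|=O(\omega_\kappa(r))\quad\text{as } r\to0 .$$
\end{defn}

\begin{defn}
A Borel subset of $\C$ is \emph{$\mathcal C_\kappa$-negligible} if it meets every curve of class $\mathcal C_\kappa$ in a set of zero length.
\end{defn}

We prove that, almost surely:\\
- the trace is not $\mathcal C_6$-negligible, so that it meets a Lipschitz graph in a set of positive length;\\
- the trace is $\mathcal C_{-2}$-negligible, so that it meets all curves with a H\"older continuous tangent in sets of zero length.

\medskip

Section \ref{smodel} introduces crossing numbers, a tree of segments, and the X-ray estimate that drives the construction. The two results are stated as Theorems \ref{thyes} and \ref{thno} in Section \ref{sresults}, where they are also compared with earlier work. Section \ref{sconcl} lists what remains open. The proofs of the theorems occupy Sections \ref{syes} and \ref{sno}.

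\section{The crossing model and its X-ray transforms}\label{smodel}

We write $D(z,r)$ for an open disk, $\D=D(0,1)$, and $|E|$ for the Lebesgue measure of $E\subset\R$. The Green function $G_O$ of a domain $O$ is normalized so that $G_O(x,z)+\log|x-z|$ is harmonic near $x=z$. The positive constants $c$ and $C$ may change from line to line.

\subsection{Crossing numbers}

Consider an annulus with center $z$ and radii $r<R$, and a continuous path started outside $D(z,r)$. Put $t_0=0$. Let $s_k$ be the first time from $t_{k-1}$ on at which the path is in $\overline D(z,r)$, and let $t_k$ be the next time at which it is on $\partial D(z,R)$. The pieces of the path over the intervals $[s_k,t_k]$ are called the \emph{strands} of the annulus. We denote their number by $N$, and we call
$$U=N\log(R/r)$$
the \emph{density} of the path in the annulus.

\begin{lem}\label{green}
Let $O$ be a disk or a half-disk containing $\overline D(z,R)$. For a Brownian motion started at $x\in O\setminus D(z,r)$ and stopped on leaving $O$,
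$$\E_xU=G_O(x,z),\qquad \E_xU^2\le 2\,G_O(x,z)\max_{|y-z|=r}G_O(y,z).$$
\end{lem}

\begin{proof}
Put $u=G_O(\cdot,z)$ and $M=\log(R/r)$. The function $u$ is bounded and harmonic in $O\setminus\overline D(z,r)$ and vanishes on $\partial O$, so its mean does not change between strands. Since $u+\log|\cdot-z|$ is harmonic on $\overline D(z,R)$, the mean decrease of $u$ along a strand is $M$. Hence
$$u(x)=M\sum_{i\le k}\Prob_x(N\ge i)+\E_x[u(B_{t_k});N\ge k],$$
and the last term tends to $0$. For the second moment, write $N^2\le2\sum_{k\le N}(N-k+1)$ and apply the first formula at the times $s_k$.
\end{proof}

The next lemma is a standard decoupling estimate, of the kind used in \cite{DPRZ}.

\begin{lem}\label{decouple}
Start a Brownian motion on $\partial D(0,r)$ and stop it on $\partial D(0,R)$, with $R/r$ large. Let $\zeta$ be the path up to its last visit to $\overline D(0,r)$. The conditional law of $\zeta$ given the exit point has density $1+O(\sqrt{r/R})$ with respect to the law of $\zeta$.
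\end{lem}

\begin{proof}
Put $\rho=\sqrt{rR}$. From a point of $\partial D(0,\rho)$, the motion exits before hitting $\overline D(0,r)$ with probability $1/2$. The exit law from any point of $\overline D(0,\rho)$ has density $1+O(\rho/R)$ with respect to the uniform law. Subtracting the paths that hit $\overline D(0,r)$, we see that from $\partial D(0,\rho)$ the exit law restricted to the other paths has density $\frac12(1+O(\rho/R))$.

Let $t_1,t_2,\dots$ be the final times of the strands of the annulus with radii $r$ and $\rho$, and let $t_N$ be the last of them. Apply the strong Markov property at $t_k$ on the event $\{N\geq k\}$ and sum over $k$. This shows that the joint law of the path up to $t_N$ and of the exit point has density $1+O(\rho/R)$ with respect to the product of the first marginal and the uniform law. Finally, $\zeta$ is a function of the path up to $t_N$.
\end{proof}

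\subsection{The tree of segments}\label{sstree}

Let $n_0$ be a large integer. No constant below depends on it, except in Section \ref{ssreg}. For $n\ge n_0$ put
$$\theta_n=\frac{(\log n)^4}{n},\qquad m_n=2n^{16},\qquad \ell_{n+1}=\frac{\ell_n}{m_n\cos\theta_n},$$
$$r_n=n^2\ell_n,\qquad R_n=n^{12}\ell_n,$$
where $\ell_{n_0}$ is chosen so that $R_{n_0}=1/4$.

The \emph{root} $S_0$, of generation $n_0$, is the horizontal segment of length $\ell_{n_0}$ centered at $1/2$. Let $S$ be an oriented segment of generation $n$ and length $\ell_n$. We describe everything attached to $S$ in the coordinates, obtained by a direct similarity, in which $S=[-1,1]$. The two \emph{tents} $T^\pm$ are the polygonal lines with vertices $-1$, $\pm i\tan\theta_n$, $1$. Each tent is cut into $m_n$ equal segments $S^\pm_1,\dots,S^\pm_{m_n}$, oriented from $-1$ to $1$. These are the \emph{children} of $S$, and their true length is $\ell_{n+1}$. In this way we obtain a deterministic tree. Segments are regarded as distinct when they are distinct vertices of the tree.

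The annulus of $S$ is centered at its midpoint and has true radii $r_n$ and $R_n$. Its closed outer disk is denoted by $D(S)$. We stop $B$ at its exit time $\tau$ from $\D$, and we write $N(S)$ and $U(S)$ for the number of strands and the density of this annulus.

Next we let the path choose one of the two tents. In the coordinates of $S$, put $J=[-1/2,1/2]$ and $w=\theta_n/4$. A \emph{trial} begins when the path hits $J$, and ends when the path is at distance $w$ from that hitting point. The next trial begins at the next visit to $J$. The \emph{vote} of a trial is the sign of the imaginary part of its endpoint. We set $\sigma(S)=+$ if the sum of the votes is nonnegative, and $\sigma(S)=-$ otherwise.

In these coordinates the disks $D(S_j^\pm)$ have radius $O(n^{-4})$, and $J$ is at distance $\frac12\sin\theta_n$ from the tents. Two facts follow.
\begin{itemize}
\item[(G1)] The disks $D(S_j^\pm)$ lie in $D(0,2)$, hence in the inner disk of $S$. They do not meet the closed $w$-neighborhood of $J$.
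\item[(G2)] For all but a proportion $O(n^{-3})$ of the indices $j$, the disks $D(S_j^\pm)$ do not meet the real axis. Such indices are called \emph{regular}.
\end{itemize}

\subsection{X-ray transform}

The X-ray transforms of the density along the two tents of $S$ are the averages
$$X^\pm=\frac1{m_n}\sum_{j=1}^{m_n}U(S_j^\pm).$$
They have almost the same mean. The next lemma shows that the chosen tent gains a term of order $\sqrt{\theta_n}$.

\begin{lem}\label{xray}
Let $S$ be of generation $n$. Replace the path by $N\ge1$ independent Brownian motions, started at given points of the inner circle of $S$ and stopped on its outer circle. Add up their densities and their votes, and put $U=N\log(R_n/r_n)$ and $\sigma=\sigma(S)$. Then, for all $j$,
\begin{equation}\label{moments}
\E\, U(S_j^\pm)=U(1+O(n^{-2})),\qquad \operatorname{Var}U(S_j^\pm)\le CU\log n,
\end{equation}
and
\begin{equation}\label{gain}
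\E X^\sigma\ge U(1-Cn^{-2})+c\sqrt{\theta_nU}.
\end{equation}
\end{lem}

\begin{proof}
We work in the coordinates of $S$, where the radii are $r=2n^2$ and $R=2n^{12}$. Write $\theta=\theta_n$, $m=m_n$, $M=10\log n$, so that $U=NM$. Let $z_j$ be the midpoint of $S_j^+$, and write $G=G_{D(0,R)}$. The explicit formula for $G$ gives
\begin{equation}\label{Gest}
G(x,z)=M+O(n^{-2})\quad(|x|=r,\ |z|\le1),\qquad G(y,z)\le\log\frac{2R}{|y-z|}.
\end{equation}
The inner radius of a child is at least $cn^{-14}$. So (\ref{moments}) follows from Lemma \ref{green} and independence. Since $U\ge M$, we also have $\|U(S_j^\pm)\|_2\le CU$. As $X^\sigma=\frac12(X^++X^-)+\frac\sigma2(X^+-X^-)$, it remains to prove that
\begin{equation}\label{goal}
\E[\sigma(X^+-X^-)]\ge c\sqrt{\theta U}-CUn^{-2}.
\end{equation}

a. \emph{The number of votes.} The function $u(x)=\int_JG(x,s)\,ds$ is bounded, continuous, harmonic off $J$, and zero on the outer circle. During a trial started at $y\in J$, its mean decreases by
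$$\int_{J\cap D(y,w)}\log\frac{w}{|s-y|}\,ds\in[w,2w].$$
Arguing as in Lemma \ref{green}, we find that the number $Q_1$ of trials of one motion started at $x$ satisfies
$$\frac{u(x)}{2w}\le\E_xQ_1\le\frac{u(x)}w,\qquad \E_xQ_1^2\le2\Big(\frac{\max u}{w}\Big)^2.$$
By (\ref{Gest}), $u=M+O(n^{-2})$ on the inner circle and $\max u\le C\log n$. The total number $Q$ of votes therefore satisfies
\begin{equation}\label{Q}
\E Q\ge cU/\theta,\qquad \|Q\|_2\le CU/\theta.
\end{equation}

b. \emph{Reflection.} Let $\mathcal R$ be the $\sigma$-field generated by the folded paths $\re+i|\im|$ of the $N$ motions. The exit times and the times of the trials are $\mathcal R$-measurable. Each motion consists of an initial piece, up to its first visit to the real axis, followed by excursions $e$ from that axis. Given $\mathcal R$, the signs $\varepsilon_e$ of these excursions are independent and uniform (see \cite[Chapter XII]{RY}).

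Call $e$ a \emph{voter} if a trial ends during $e$. Trials begin on the axis, so there are exactly $Q$ voters, and the votes are their signs. If $e$ is not a voter, then $\E[\sigma\varepsilon_e\mid\mathcal R]=0$. If it is, symmetry between the voters and Khintchine's inequality give
$$\E[\sigma\varepsilon_e\mid\mathcal R]=\frac1Q\,\E\Big[\,\Big|\sum_{\text{voters}}\varepsilon_{e'}\Big|\;\Big|\;\mathcal R\Big]\ge\frac1{\sqrt{2Q}}.$$
Let $a_e\ge0$ be the sum, over regular $j$, of the densities of the folded excursion $e$ in the annuli of the $S_j^+$, divided by $m$. It is $\mathcal R$-measurable. For regular $j$, the annuli of $S_j^+$ and $S_j^-$ are mirror images that avoid the axis. Hence
$$X^+-X^-=\sum_e\varepsilon_ea_e+Z,$$
where $Z$ collects the irregular indices and the contributions of the initial pieces to the regular ones. By (G2) and (\ref{moments}), the irregular indices contribute at most $CUn^{-3}$ to $\E|Z|$. By Lemma \ref{green}, each initial piece contributes at most the average over regular $j$ of $G_O(x,z_j)$, where $O$ is the upper half of $D(0,R)$ and $x$ is the folded starting point. We have $G_O(x,z_j)\le\log(|x-\overline{z_j}|/|x-z_j|)\le C/r$. So $\E|Z|\le CUn^{-2}$, and
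\begin{equation}\label{YQ}
\E[\sigma(X^+-X^-)]\ge\E\Big[\frac{Y}{\sqrt{2Q}}\Big]-CUn^{-2},\qquad Y=\sum_{\text{voters}}a_e,
\end{equation}
with the convention $0/0=0$.

c. \emph{The contribution of the voters.} Given the past, a trial ends at distance at least $w/2$ from the axis with probability $2/3$. Let $y$ be the folded endpoint in that case. At least $c\theta m$ indices $j$ satisfy $|\re z_j-\re y|\le\theta$. They are regular, and $\im z_j\in[\theta/3,2\theta]$. The domain $O$ contains the upper half of $D(\re y,10\theta)$, so by scaling $G_O(y,z_j)\ge c$ for these $j$. By Lemma \ref{green}, the remainder of the excursion contributes at least $c\theta$ to $a_e$ in conditional mean. Summing over the trials and using (\ref{Q}), we get
$$\E Y\ge c\theta\,\E Q\ge cU.$$
On the other hand $Y\le X^++X^-$, so $\E[YQ]\le\|Y\|_2\|Q\|_2\le CU^2/\theta$. H\"older's inequality now gives
$$\E\Big[\frac Y{\sqrt Q}\Big]\ge\frac{(\E Y)^{3/2}}{(\E[YQ])^{1/2}}\ge c\sqrt{\theta U}.$$
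Together with (\ref{YQ}), this proves (\ref{goal}).
\end{proof}

\section{Rectifiability properties}\label{sresults}

\subsection{The rough case}

\begin{thm}\label{thyes}
Almost surely, there is a curve of class $\mathcal C_6$ that meets $B[0,1]$ in a set of positive length. In particular, $B[0,1]$ meets a Lipschitz graph in a set of positive length.
\end{thm}

The second assertion follows from the first, because a $C^1$ curve with nonvanishing derivative is a finite union of Lipschitz graphs over the coordinate axes. Thus the trace is not purely unrectifiable. By the Lebesgue density theorem, it even contains a proportion arbitrarily close to one of the length of suitable $C^1$ arcs.

The following heuristic explains the parameters. Along a branch of the tree, $\sqrt U$ fluctuates like a random walk, up to logarithmic factors, and the branch misses the trace if this walk reaches $0$. By (\ref{gain}), the votes add a drift of order $\sqrt{\theta_n}$. The drift dominates when $\sum_{k\le n}\sqrt{\theta_k}$ is much larger than $\sqrt n$, whereas the length stays finite when $\sum\theta_k^2<\infty$. Both conditions hold for $\theta_n$ slightly larger than $1/n$. The direction of the curve then varies by about $n^{-1/2}$ after generation $n$.

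\subsection{The smooth case}

The exponent $1/2$ obtained in this way cannot be improved.

\begin{thm}\label{thno}
Almost surely, $B[0,\infty)$ is $\mathcal C_{-2}$-negligible.
\end{thm}

Consequently, curves whose tangent has modulus of continuity $(\log1/r)^{-\alpha}$ can meet the trace in positive length when $\alpha<1/2$, and cannot when $\alpha>1/2$.

\subsection{Comparison with earlier results}

Theorem \ref{thno} contains the absence of segments proved in \cite{Pe}, and extends it to an infinite-dimensional class of curves. Theorem \ref{thyes} stands in contrast with fractal percolation, which is almost surely purely unrectifiable \cite{BJJKP}. In that model a point is removed with a fixed probability at each scale, while for Brownian motion the risk can be made summable.

The balance between a gain $\sqrt\theta$ and a cost $\theta^2$ is not new, and neither is the use of iterated tents. They go back to the grid matching problem of Leighton and Shor \cite{LS}. They appear in the work of Ding and Goswami \cite{DG} on Liouville first passage percolation, of Ding and Wirth \cite{DW} on the random field Ising model, and of Otto, Palmieri and Wagner \cite{OPW} on curves in a Brownian potential. The chaining of Section \ref{sschain} belongs to the same circle of ideas; see also \cite{Ta}. In those works a curve optimizes a sum of independent or Gaussian weights. Here the medium is a single Brownian path, and individual points of the curve have to be hit. The reflection of excursions supplies the independence that is needed. Following crossing numbers through nested annuli is the method of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}.

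\section{Conclusion}\label{sconcl}

The X-ray images of a Brownian path are irregular enough to guide a $C^1$ curve into it, and they determine the critical modulus of continuity of the tangent up to a power of $\log\log1/r$. We have not tried to find the exact power, which lies between $-2$ and $6$. Our construction places a set of positive length on the trace, but not a whole arc. It does not decide whether the trace contains a rectifiable arc, and Burdzy's question is not settled by it.

\section{Proof of the existence theorem}\label{syes}

\subsection{One generation}

Put
$$b_n=n(\log n)^3,\qquad g(u)=(1-u)_+^2 .$$
Let $S$ be a segment of the tree. Removing the strands of $S$ from $B[0,\tau]$ leaves $N(S)+1$ \emph{outer pieces}. Let $\mathcal G_S$ be the $\sigma$-field generated by $N(S)$ and by these pieces, each shifted to start at time $0$. By the strong Markov property, the strands are conditionally independent given $\mathcal G_S$. Each of them is a Brownian motion from its initial point, stopped on $\partial D(S)$ and conditioned on its exit point.

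\begin{lem}\label{step}
For every segment $S$ of generation $n$,
$$\E\Big[\frac1{m_n}\sum_{j}g\Big(\frac{U(S_j^{\sigma(S)})}{b_{n+1}}\Big)\;\Big|\;\mathcal G_S\Big]\le g\Big(\frac{U(S)}{b_n}\Big)+\frac{C}{n(\log n)^2}.$$
\end{lem}

\begin{proof}
Write $U=U(S)$. If $U=0$, the left side equals $g(0)$. Otherwise, note that by (G1) the votes of $S$ and the densities of its children depend only on the strands of $S$, each taken up to its last visit to the inner disk. By Lemma \ref{decouple}, removing the conditioning on the exit points of at most $n^2$ strands costs $O(n^2\cdot n^{-5})$ in total variation. Since $0\le g\le 1$ on $[0,\infty)$, this error is harmless, and Lemma \ref{xray} may be applied to that many strands.

a. \emph{The case $0<U\le2b_n$.} There are at most $n^2$ strands. Let $j$ be a uniform index independent of everything else, and put $u=U/b_n$ and $v=U(S_j^\sigma)/b_{n+1}$. We have $b_n/b_{n+1}\ge1-2/n$ and $\sqrt{\theta_n/b_n}=\sqrt{\log n}/n$. So (\ref{gain}) gives, for $n_0$ large,
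$$\E v\ge u\Big(1-\frac2n\Big)\Big(1-\frac C{n^2}+\frac{c\sqrt{\log n}}{n}\Big)\ge u.$$
Bounding $(v-u)^2$ by the sum of its values for the two signs, we get from (\ref{moments})
$$\E(v-u)^2\le \frac{C\log n}{b_n}+\frac{C}{n^2}.$$
Since $g'\le0$ and $g(v)\le g(u)+g'(u)(v-u)+(v-u)^2$, the claim follows.

b. \emph{The case $U>2b_n$.} Keep the smallest number of initial strands whose total density exceeds $2b_n$. By (\ref{moments}), their contribution to $U(S_j^\pm)$ has mean at least $2b_n(1-Cn^{-2})$ and variance at most $Cb_n\log n$. The other strands can only increase $U(S_j^\pm)$. By Chebyshev's inequality, the probability that $U(S_j^+)$ or $U(S_j^-)$ is less than $b_{n+1}$ is at most $C\log n/b_n$. Outside this event the $j$-th term of the sum vanishes.
\end{proof}

\subsection{The limit curve}

Call the root \emph{selected}. If $S$ is selected, declare its children $S_j^{\sigma(S)}$ selected as well. The selected segments of generation $n$ form a polygonal line with $1/\lambda_n$ sides, where $\lambda_n=\prod_{n_0\le k<n}m_k^{-1}$. Let $\Gamma_n:[0,1]\to\C$ be its parametrization with constant speed. Each side corresponds to an \emph{interval of generation $n$}, of length $\lambda_n$. Let $S_n(t)$ be the side that corresponds to the interval containing $t$. We have
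\begin{equation}\label{riesz}
\Gamma_{n+1}'(t)=\Gamma_n'(t)\,\frac{e^{i\eta_n(t)\theta_n}}{\cos\theta_n},\qquad \|\Gamma_{n+1}-\Gamma_n\|_\infty\le\theta_n\ell_n,
\end{equation}
where $\eta_n$ equals $\sigma(S)$ on the first half of the interval of $S$ and $-\sigma(S)$ on the second half. Since $\sum\theta_n^2<\infty$, the speeds $\ell_n/\lambda_n$ increase to a finite limit. Hence $\Gamma_n$ converges uniformly to a Lipschitz map $\Gamma$.

The event $H=\{U(S_0)\ge b_{n_0}\}$ has positive probability. For a segment $S$ of the tree, the event
$$H_S=H\cap\{S\text{ is selected}\}$$
belongs to $\mathcal G_S$. Indeed, by (G1) the strands of $S$ do not overlap with the trials of any strict ancestor of $S$. If $S\neq S_0$, they also stay in the inner disk of the root. So the votes of the strict ancestors and the number $N(S_0)$ can be read from the outer pieces.

Put
$$p_n=\E\Big[\ind_H\int_0^1g\big(U(S_n(t))/b_n\big)\,dt\Big]=\lambda_n\sum_{S}\E\big[\ind_{H_S}\,g(U(S)/b_n)\big],$$
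where the sum runs over generation $n$ of the tree. Then $p_{n_0}=0$, and Lemma \ref{step} gives $p_{n+1}\le p_n+C\,\Prob(H)/(n(\log n)^2)$. We fix $n_0$ so large that $p_n\le\Prob(H)/2$ for all $n$. As $g(0)=1$, this implies
$$\E\big[\,|\{t:N(S_n(t))\ge1\}|\;\big|\;H\big]\ge\tfrac12\qquad(n\ge n_0).$$
If $N(S_n(t))\ge1$, then $\Gamma(t)$ is within distance $r_n+C\ell_n$ of the compact set $B[0,\tau]$. By the reverse Fatou lemma, the set
$$E=\{t\in[0,1]:\Gamma(t)\in B[0,\tau]\}$$
satisfies $\E[\,|E|\mid H]\ge1/2$. In particular $\Prob(|E|>0)>0$.

\subsection{Regularity}\label{ssreg}

Fix a realization for which $|E|>0$. Each $\eta_n$ is constant on the intervals of generation $n+1$ and has mean zero on those of generation $n$. Under Lebesgue measure, the $\eta_n$ are therefore independent uniform signs. We have $\sum_{k\ge n}\theta_k^2\le C(\log n)^8/n$ and $\sum 1/m_n<\infty$. By Hoeffding's inequality and the Borel--Cantelli lemma, almost every $t$ has the following two properties for all large $n$:
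\begin{itemize}
\item[(i)] the series $\sum_{k\ge n}\eta_k(t)\theta_k$ converges, and its modulus is at most $n^{-1/2}(\log n)^5$;
\item[(ii)] $t$ lies neither in the first nor in the last subinterval of generation $n+1$ of its interval of generation $n$.
\end{itemize}
Choose a large $n_1$ and a compact set $F\subset E$ of positive measure, contained in one interval of generation $n_1$, on which (i) and (ii) hold for all $n\ge n_1$. By (\ref{riesz}), the limit $V=\lim\Gamma_n'$ exists on $F$, and $|V|$ is a positive constant.

Let $s\ne t$ be in $F$, and let $n\ge n_1$ be the last generation at which they share an interval. By (ii), $|s-t|\ge\lambda_{n+2}$. On the shared interval, $\Gamma_n'$ is a constant $v$. There (\ref{riesz}) gives $|\Gamma_{n+2}'-v|\le C\theta_n$ and $|\Gamma-\Gamma_{n+2}|\le C\theta_n\lambda_{n+2}$. Hence
$$|\Gamma(s)-\Gamma(t)-v(s-t)|\le C\theta_n|s-t|.$$
By (i), both $|V(s)-v|$ and $|V(t)-v|$ are at most $Cn^{-1/2}(\log n)^5$. Moreover $\log(1/|s-t|)\le Cn\log n$, which implies $n^{-1/2}(\log n)^5\le C\omega_6(|s-t|)$. We conclude that, for $s,t\in F$,
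\begin{align*}
|V(s)-V(t)|&\le C\omega_6(|s-t|),\\
|\Gamma(s)-\Gamma(t)-V(t)(s-t)|&\le C|s-t|\,\omega_6(|s-t|).
\end{align*}
The function $\omega_6$ is increasing and concave near $0$. By Whitney's extension theorem with a modulus of continuity \cite[Chapter VI]{St}, these two inequalities yield a $C^1$ map $\gamma$ with $\gamma=\Gamma$ and $\gamma'=V$ on $F$, whose derivative has modulus $O(\omega_6)$. On a small interval around a density point of $F$, the map $\gamma$ is bi-Lipschitz and $\gamma'$ does not vanish. The image of this interval is a curve of class $\mathcal C_6$ that meets $B[0,\tau]$ in positive length.

Finally, apply the construction to the Brownian motions $2^kB(4^{-k}\,\cdot)$. The corresponding events $\{|E|>0\}$ have the same positive probability, and the $k$-th one depends only on $B$ up to its exit from $D(0,2^{-k})$. By Blumenthal's zero-one law, almost surely infinitely many of them occur. These exit times are eventually less than $1$, and Theorem \ref{thyes} is proved.\qed

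\section{Proof of the negligibility theorem}\label{sno}

We first show that a Gaussian microball field has the same one-point statistics along all curves of class $\mathcal C_{-2}$. We then use the fact that the Gaussian free field is essentially bounded below on a set that contains Brownian paths.

\subsection{Gaussian microballs}

Let $\varphi$ be a smooth radial function supported in $\D$ with $\int\varphi^2=1$, and let $W$ be a white noise on $\C\times(0,\infty)$. For $k\in\mathbb Z$ put
$$\phi_k(z)=\int_{\C\times(2^{-k-1},2^{-k})}\varphi\Big(\frac{z-\xi}{r}\Big)\,r^{-3/2}\,W(d\xi,dr).$$
The sum $\sum_{k\ge0}\phi_k$ is a Gaussian version, with smooth grains, of the model of \cite{BE} at $m=0$. Modulo constants, $\sum_{k\in\mathbb Z}\phi_k$ has covariance $-\log|z-z'|$, so it is the whole-plane free field, and its part with $k<0$ is smooth. By the Markov property of that field, there is a zero-boundary Gaussian free field $h$ in $\D$ such that
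\begin{equation}\label{gff}
h=\sum_{k\ge0}\phi_k+q\quad\text{in }\D,
\end{equation}
where $q$ is a random continuous function in $\D$.

Let $\rho$ be a smooth probability density supported in $\D$. For a large integer $K$, put $\rho_K=4^K\rho(2^K\cdot)$ and
$$\chi_k=\phi_k*\rho_K\quad(0\le k<K),\qquad \chi_K=\sum_{k\ge K}\phi_k*\rho_K,$$
$$\Phi_k=\chi_0+\dots+\chi_k,\qquad \Phi=\Phi_K,\qquad\Phi_{-1}=0.$$
The $\chi_k$ are independent, smooth, stationary, centered Gaussian fields. The value $\chi_k(z)$ depends only on the noise with $|\xi-z|\le2^{1-k}$. By scaling, the derivatives of $\chi_k$ of order $l\le2$ have variance at most $C4^{lk}$, and $\operatorname{Var}\Phi(z)=K\log2+O(1)$. Put
$$\Omega_k=\Big\{\sup_{\D}|\nabla\chi_k|\le C_12^k\sqrt K\Big\},\qquad\Omega=\bigcap_{k=0}^K\Omega_k .$$
The Borell--TIS inequality on $O(4^k)$ squares of side $2^{-k}$ shows that $\Prob(\Omega)\to1$ as $K\to\infty$, provided that $C_1$ is large enough.

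\subsection{X-ray transforms along graphs}\label{sschain}

Fix a compact interval $I$ with $0<|I|\le1$ and a large integer $A$. Constants may now depend on them. Let $\mathcal F=\mathcal F(I,A)$ be the set of $C^1$ functions $f$ on $I$ whose graph lies in $\overline D(0,1-1/A)$ and which satisfy
$$|f'|\le1,\qquad |f'(x)-f'(y)|\le A\,\omega_{-2}(|x-y|)\quad\text{for }0<|x-y|\le1/A .$$
Fix a smooth function $\psi:\R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Let $p<1$ be its mean under the centered Gaussian law of variance $\log2$.

\begin{prop}\label{uniform}
As $K\to\infty$,
$$\sup_{f\in\mathcal F}\bigg|\frac1{|I|}\int_I\psi\Big(\frac{\Phi(x,f(x))}{\sqrt K}\Big)dx-p\bigg|\longrightarrow0\quad\text{in probability.}$$
\end{prop}

\begin{proof}
For $-1\le k\le K$ put
$$\psi_k(u)=\E\,\psi\big(K^{-1/2}(u+\chi_{k+1}(0)+\dots+\chi_K(0))\big).$$
Then $\psi_{-1}(0)\to p$, $|\psi_k'|\le CK^{-1/2}$ and $|\psi_k''|\le CK^{-1}$. For $0\le k\le K$, and for continuous $f$ with graph in $\D$, define
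$$d_k(z)=\big(\psi_k(\Phi_k(z))-\psi_{k-1}(\Phi_{k-1}(z))\big)\ind_{\Omega_0\cap\dots\cap\Omega_{k-1}},$$
$$Z(f)=\sum_{k=0}^K\int_Id_k(x,f(x))\,dx.$$
On $\Omega$ the sum telescopes, so it suffices to prove that $\sup_{\mathcal F}|Z|\to0$ in probability.

a. \emph{The increments have index $1/2$.} We claim that, for $t\in\R$,
\begin{equation}\label{subg}
\E e^{t(Z(f)-Z(\tilde f))}\le e^{Ct^2\|f-\tilde f\|_1/K},\qquad \E e^{tZ(f)}\le e^{Ct^2/K}.
\end{equation}
Condition on $\chi_0,\dots,\chi_{k-1}$ and assume that $\Omega_0\cap\dots\cap\Omega_{k-1}$ holds. Then $d_k(z)=\delta(\Phi_{k-1}(z),\chi_k(z))$ is centered, where
$$\delta(u,v)=\E[\psi_k(u+v)-\psi_k(u+\chi_k(0))].$$
We have $|\delta|\le CK^{-1/2}(1+|v|)$, $|\partial_v\delta|\le CK^{-1/2}$ and $|\partial_u\delta|\le CK^{-1}(1+|v|)$. Also, $\Phi_{k-1}$ is $C2^k\sqrt K$-Lipschitz in $\D$. It follows that the conditional subgaussian norms $\|\cdot\|_*$ satisfy
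$$\|d_k(z)\|_*\le CK^{-1/2},\qquad\|d_k(z)-d_k(z')\|_*\le CK^{-1/2}\min(1,2^k|z-z'|).$$
Put $Y(x)=d_k(x,f(x))-d_k(x,\tilde f(x))$ for $x\in I$, and $Y=0$ elsewhere. With $L=5\cdot2^{-k}$, the variables $Y(x+iL)$, $i\in\mathbb Z$, are conditionally independent and centered. Therefore
\begin{align*}
\Big\|\int_IY\Big\|_*^2&\le C\Big(\int_0^L\Big(\sum_i\|Y(x+iL)\|_*^2\Big)^{1/2}dx\Big)^2\le CL\int_I\|Y(x)\|_*^2\,dx\\
&\le\frac CK\int_I2^{-k}\min\big(1,2^k|f(x)-\tilde f(x)|\big)^2dx.
\end{align*}
This bound is deterministic, and $\sum_{k\geq0}2^{-k}\min(1,2^ks)^2\le Cs$ for $s\ge0$. Successive conditioning gives the first inequality in (\ref{subg}). The second is obtained in the same way.

b. \emph{Chaining.} For $f\in\mathcal F$, let $f_j$ be its piecewise linear interpolation on the partition of $I$ into $2^j$ equal parts. Let $\pi_jf$ be obtained from $f_j$ by rounding the values at the nodes to multiples of $2^{-j}K^{-2}$. Since $|f'|\le1$, there are at most $\exp(C2^j\log K)$ possible functions $\pi_jf$. With $e_j=\|f'_{j+1}-f_j'\|_2$, we have
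$$\|\pi_{j+1}f-\pi_jf\|_1\le C2^{-j}(e_j+K^{-2}).$$
Apply (\ref{subg}) and a union bound to all the functions $\pi_0f$ and all the pairs $(\pi_jf,\pi_{j+1}f)$. Outside an event of probability $O(\sum_{j\geq0}K^{-2^j})$, we get for all $f\in\mathcal F$ and all $j$
$$|Z(\pi_0f)|\le C\sqrt{\frac{\log K}K},\qquad|Z(\pi_{j+1}f)-Z(\pi_jf)|\le C\sqrt{\frac{\log K}K}\,\Big(\sqrt{e_j}+\frac1K\Big).$$
On $\Omega$ the function $\psi(\Phi/\sqrt K)$ is $C2^K$-Lipschitz in $\D$, so $|Z(f)-Z(\pi_{2K}f)|\le C2^{-K}$. With probability tending to one, we thus have
\begin{equation}\label{chain}
|Z(f)|\le C\sqrt{\frac{\log K}K}\Big(1+\sum_{j<2K}\sqrt{e_j}\Big)\qquad\text{for all }f\in\mathcal F.
\end{equation}

c. \emph{Use of the smoothness.} The functions $f'_{j+1}-f'_j$ are orthogonal. For large $l$, this gives
$$\sum_{j\ge l}e_j^2\le\|f'-f_l'\|_2^2\le C\omega_{-2}(2^{-l})^2\le\frac C{l(\log l)^{4}}.$$
By H\"older's inequality,
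$$\sum_{l\le j<2l}\sqrt{e_j}\le l^{3/4}\Big(\sum_{j\ge l}e_j^2\Big)^{1/4}\le\frac{C\sqrt l}{\log l}.$$
Summing over dyadic $l$, we get $\sum_{j<2K}\sqrt{e_j}\le C\sqrt K/\log K$. The right side of (\ref{chain}) is therefore $O((\log K)^{-1/2})$, uniformly in $f$.
\end{proof}

\subsection{Back to Brownian motion}

Let $\A\subset\overline\D$ be the first passage set of level $-1$ of the field $h$. We use two results of Aru, Lupu and Sep\'ulveda.
\begin{itemize}
\item[(F1)] \cite{ALS1} The set $\A$ is a random compact set, and $\A\cup\partial\D$ is connected. One has $h=h^{\A}+\nu-1$, where $\nu$ is a nonnegative measure and where, given $\A$, the field $h^\A$ is a zero-boundary Gaussian free field in $\D\setminus\A$.
\item[(F2)] \cite{ALS2} Superpose a critical Brownian loop soup in $\D$ and an independent Poisson process of boundary-to-boundary Brownian excursions, whose intensity is a suitable positive multiple of the excursion measure. The closure of the union of the clusters that contain an excursion has the law of $\A$.
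\end{itemize}

\begin{lem}\label{fps}
Almost surely, $\A\cap\D$ is $\mathcal C_{-2}$-negligible.
\end{lem}

\begin{proof}
Suppose not, and fix $p'\in(p,1)$. After a rotation by a multiple of $\pi/4$, a short arc of class $\mathcal C_{-2}$ in $\D$ is the graph of a function in some $\mathcal F(I,A)$. The law of $\A$ is invariant under rotations. By the Lebesgue density theorem and countability, there are a rational interval $I$ and an integer $A$ such that the following event $\mathcal E$ has positive probability: for some $f\in\mathcal F(I,A)$, the set
$$E_f=\{x\in I:(x,f(x))\in\A\}$$
has measure at least $p'|I|$. The class $\mathcal F$ is compact in the uniform norm, and $|E_f|$ is a Borel function of $(\A,f)$. By measurable selection, we may choose such an $f$ on $\mathcal E$ as a function of $\A$.

Let $z\in\A$ lie on the graph of $f$. The components of $\D\setminus\A$ are simply connected. For $u,v\in D(z,2^{-K})\setminus\A$, Koebe's theorems therefore give
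$$G_{\D\setminus\A}(u,v)\le\log\Big(2+\frac{C2^{-K}}{|u-v|}\Big).$$
So, given $\A$, the centered variable $h^\A*\rho_K(z)$ has variance at most $C$. By (\ref{gff}) and (F1), for large $K$,
$$\Phi(z)\ge h^\A*\rho_K(z)-1-\sup_{D(0,1-1/(2A))}|q|.$$
By Chebyshev's inequality and Fubini's theorem, the measure of the set of $x\in E_f$ with $\Phi(x,f(x))<-\sqrt K$ tends to $0$ in probability on $\mathcal E$. On this event, the average in Proposition \ref{uniform} is thus at least $p'-o(1)$ in probability. This contradicts the proposition.
\end{proof}

By (F2) and Lemma \ref{fps}, almost every path under the excursion measure has a $\mathcal C_{-2}$-negligible range in $\D$. The paths that hit $\partial D(0,1/2)$ have positive measure, and from that hitting time on they evolve as a Brownian motion stopped on $\partial\D$. Negligibility is invariant under translations. Hence a Brownian motion, stopped when it is first at distance $1/4$ from its starting point, almost surely has a $\mathcal C_{-2}$-negligible range. By the strong Markov property, $B[0,\infty)$ is a countable union of such ranges. This proves Theorem \ref{thno}.\qed

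\end{document}
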